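\documentclass[12pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\bb}[1]{\mathbb{#1}}
\newcommand{\cl}[1]{\mathcal{#1}}
\newcommand{\ep}{\varepsilon}
\renewcommand{\phi}{\varphi}
\newcommand{\ol}{\overline}
\newcommand{\ip}[1]{\langle #1 \rangle}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\qand}{\quad\text{and}\quad}

\begin{document}

\title[Spectral sets that are not complete]{Spectral sets that are not complete\\ up to any constant}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct three commuting contractions which satisfy von Neumann's inequality, but are not jointly similar to any triple with a commuting unitary dilation. Thus the contractive unital homomorphisms of the polydisc algebra $A(\bb D^d)$ are all completely bounded if and only if $d\le2$. The examples can be made to satisfy von Neumann's inequality for matrix polynomials of any prescribed size. The same phenomenon occurs on every bounded symmetric domain other than a ball or a product of two balls, on the tetrablock, and on the symmetrized polydisc in dimension at least three. In particular, a product of three numerical ranges can be a spectral set without being a complete $C$-numerical radius set for any $C$.
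\end{abstract}

\maketitle

\stepcounter{section}

In 1970, Parrott \cite{Parrott} found three commuting contractions which satisfy von Neumann's inequality and yet have no commuting unitary dilation. So the closed tridisc can be a spectral set without being a complete spectral set. By the dilation theorems of Sz.-Nagy and Ando \cite{Ando}, this cannot happen in one or two variables. The failure in Parrott's example is a mild one, since a diagonal similarity turns his triple into one that does dilate. This raises the question of whether a similarity always repairs the failure. Equivalently, is every contractive unital homomorphism of a polydisc algebra completely bounded?

In this paper we show that the answer is negative as soon as there are three variables. The method applies to most of the other classical domains. It also shows that the complete bounds now known for the numerical range of one operator have no analogue for commuting triples, even when the scalar bound holds with constant one.

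Here are the definitions and the earlier results that are used.

Let $K\subset\bb C^d$ be compact and polynomially convex, and let $T$ be a commuting $d$-tuple of Hilbert space operators. For a matrix polynomial $G$, write $\|G\|_K=\sup_{z\in K}\|G(z)\|$. We call $K$ a {\it spectral set at level $q$} for $T$ if
\[ \|G(T)\|\le\|G\|_K \]
for all $q\times q$ matrix polynomials $G$. Level $1$ gives the usual notion of a {\it spectral set}. We call $K$ a {\it complete $C$-spectral set} if $\|G(T)\|\le C\|G\|_K$ for matrix polynomials of every size. By the theorems of Arveson \cite{Arveson} and Paulsen \cite{Paulsen84}, this holds for some $C$ exactly when $T$ is jointly similar to a tuple having a normal dilation with spectrum in the Shilov boundary of $K$.

Say that $K$ has an {\it unbounded gap} if, for every $q$ and $C$, there is a commuting tuple of matrices for which $K$ is a spectral set at level $q$ but not a complete $C$-spectral set. A direct sum then gives, for each $q$, a tuple of operators for which $K$ is a spectral set at level $q$ and is not a complete $C$-spectral set for any $C$. Let $\cl S$ denote the closed unit ball of the complex symmetric $2\times2$ matrices in the operator norm. The central result is this.

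\medskip
{\bf Theorem 2.6.}
{\it The sets $\ol{\bb D}^3$ and $\cl S$ have an unbounded gap. In particular, there are three commuting contractions which satisfy von Neumann's inequality and are not jointly similar to any triple with a commuting unitary dilation.}
\medskip

These two cases control all but two families of symmetric domains.

\medskip
{\bf Theorem 3.1.}
{\it Let $\Omega$ be a bounded symmetric domain in its convex circular realization. If $\Omega$ is neither a Euclidean ball nor a product of two Euclidean balls, then $\ol\Omega$ has an unbounded gap.}
\medskip

Some further background will place these results.

For a single operator, the numerical range is a $2$-spectral set by the recent work of Jin \cite{Jin} and of Lorist and Schwenninger \cite{LS}, and the complete version is proved in the preprint \cite{OpenAI}. Davidson, Paulsen and Woerdeman \cite{DPW} showed that complete $C$-spectral sets are the same as complete $\frac12(C+C^{-1})$-numerical radius sets. Here the second notion means that the numerical radius $w(G(T))$ replaces $\|G(T)\|$ in the definition. None of these results is needed for our proofs.

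The closest earlier results on our question are the following. Douglas and Paulsen \cite{DP} proved that a similarity does suffice on finitely connected planar domains with analytic boundary. Paulsen \cite{Paulsen92} studied homomorphisms of Parrott's type over general unit balls. Their completely bounded norms can be made large by increasing the number of variables, but on a fixed domain they stay bounded. Pisier \cite{Pisier} solved the Halmos problem with operators for which the disc is a $(1+\ep)$-spectral set but not a complete $C$-spectral set. There $\ep$ cannot be $0$. We know of no earlier example with constant exactly $1$ on any of the domains considered here.

From \cite{Pisier} we take the use of a triangular homomorphism whose corner is a derivation, twisted by matrices that have small scalar linear combinations. The matrices we need come from Haagerup and Thorbj{\o}rnsen \cite{HT}. The frequencies in Lemma~\ref{L:tridisc} are ordered as in the lexicographic examples for the Erd\H{o}s--Szekeres theorem, and the decomposition there is in the spirit of the Rademacher--Menshov argument. The main point is to arrange these frequencies so that two auxiliary homomorphisms are exactly completely contractive.

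\section{The main theorem}

We first record the one deep fact that is used.

\begin{lemma}\label{L:unitaries}
For all $D,s\ge1$ there are unitary matrices $U_1,\dots,U_D$ of a common size such that, for all $a_1,\dots,a_D\in M_s$,
\[ \Big\|\sum_k a_k\otimes U_k\Big\|\le 3\max\Big\{\Big\|\sum_k a_k^*a_k\Big\|^{1/2},\ \Big\|\sum_k a_ka_k^*\Big\|^{1/2}\Big\}. \]
\end{lemma}

\begin{proof}
Let $u_1,\dots,u_D$ be the generators of the free group $\bb F_D$ in its regular representation. For these unitaries the inequality holds with constant $2$ \cite[Proposition 1.1]{HP}. By \cite[Theorem B]{HT} there are representations $\rho_m$ of $\bb F_D$ on $\bb C^m$ such that $\|\rho_m(p)\|$ converges to the reduced norm of $p$ for every $p\in\bb C[\bb F_D]$. They define a $*$-homomorphism of $C^*_r(\bb F_D)$ into $\prod M_m/\bigoplus M_m$, which is completely contractive. Hence
\[ \limsup_m\Big\|\sum_k a_k\otimes\rho_m(u_k)\Big\|\le\Big\|\sum_k a_k\otimes u_k\Big\| \]
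for each $(a_k)$. The norms on the left are equicontinuous functions on the finite-dimensional space $M_s^D$. By compactness of its unit sphere, $U_k=\rho_m(u_k)$ works for large $m$.
\end{proof}

Let $K\subset\bb C^d$ be the closed unit ball of a norm, and let $\cl P$ be the polynomials with the matrix norms $\|\cdot\|_K$. Suppose that $\pi$ and $\pi'$ are unital homomorphisms of $\cl P$ into $\cl B(\cl L)$ and $\cl B(\cl L')$. Suppose also that $\delta_1,\dots,\delta_D:\cl P\to\cl B(\cl L,\cl L')$ are {\it derivations}, that is, linear maps with
\[ \delta_k(fg)=\pi'(f)\delta_k(g)+\delta_k(f)\pi(g). \]
For any matrices $X_1,\dots,X_D$ of a common shape, the formula
\[ \Phi_X(f)=\begin{bmatrix}\pi'(f)\otimes I&\sum_k\delta_k(f)\otimes X_k\\0&\pi(f)\otimes I\end{bmatrix} \]
defines a unital homomorphism. When the $X_k$ are the standard basis columns of $\bb C^D$ we call it the {\it column homomorphism}. When they are the standard basis rows we call it the {\it row homomorphism}.

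\begin{lemma}\label{L:twist}
Suppose that the row and column homomorphisms are completely contractive. Let $x\in\cl L$ and $y\in\cl L'$ have norm at most $1$, and let $g_1,\dots,g_D\in\cl P$ and $\ep>0$ satisfy
\begin{equation}\label{E:dual}
 \sum_{k,l}\big|\ip{\delta_k(g_l)x,y}-\ep 1_{k=l}\big|<\tfrac12\ep D .
\end{equation}
Then for every $q$ there are a commuting tuple $T$ of matrices, for which $K$ is a spectral set at level $q$, and matrices $V_1,\dots,V_D$ such that
\[ \Big\|\sum_k g_k(T)\otimes V_k\Big\|\ge\frac{\ep D}6 \qand \Big\|\sum_kc_kV_k\Big\|\le3\|c\|_2\quad(c\in\bb C^D). \]
\end{lemma}

\begin{proof}
We first reduce to finite-dimensional $\cl L$ and $\cl L'$. Let $J$ be the nilpotent Jordan block of size $N$, and put $\Theta(f)(z)=f(z_1J,\dots,z_dJ)$. By the matrix von Neumann inequality for $J$, this is a completely contractive homomorphism of $\cl P$ into $M_N(\cl P)$. Replace $\pi,\pi',\delta_k$ by their $N$th amplifications composed with $\Theta$. Replace $x,y$ by $x\otimes\xi$ and $y\otimes\xi$, where $\xi=N^{-1/2}(1,\dots,1)$. The row and column homomorphisms remain completely contractive. Since $\ip{J^j\xi,\xi}\to1$ for each $j$, condition \eqref{E:dual} persists for large $N$.

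Now $\pi$ and $\pi'$ annihilate all monomials of degree at least $N$. So $\pi(\cl P)x$ and $\pi'(\cl P)^*y$ are finite dimensional. Compressing to these spaces compresses each $\Phi_X$ to a semi-invariant subspace, and so preserves the hypotheses.

Take $U_k$ from Lemma~\ref{L:unitaries} with $s=q\max\{\dim\cl L,\dim\cl L'\}$. Let $\Phi=\Phi_X$ for $X_k=\frac13U_k$, and put $T_i=\Phi(z_i)$. Recall that if $A$ and $B$ are strict contractions, then
\[ \left\|\begin{bmatrix}A&Y\\0&B\end{bmatrix}\right\|\le1\quad\Longleftrightarrow\quad \big\|(I-AA^*)^{-1/2}\,Y\,(I-B^*B)^{-1/2}\big\|\le1 . \]
Let $f\in M_q(\cl P)$ with $\|f\|_K<1$. Suppressing the notation for amplifications, set
\[ a_k=(I-\pi'(f)\pi'(f)^*)^{-1/2}\,\delta_k(f)\,(I-\pi(f)^*\pi(f))^{-1/2}. \]
The criterion, applied to the column and row homomorphisms, gives $\sum a_k^*a_k\le I$ and $\sum a_ka_k^*\le I$. Thus $\|\frac13\sum a_k\otimes U_k\|\le1$, and the same criterion gives $\|\Phi(f)\|\le1$. So $K$ is a spectral set at level $q$ for $T$.

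Let $V_k=\ol{U_k}$. The bound on $\sum c_kV_k$ is the scalar case of Lemma~\ref{L:unitaries}. Also $\|\sum U_k\otimes V_k\|=D$, since every term fixes $\sum_i e_i\otimes e_i$. Testing the corner of $\Phi$ on $x$ and $y$, and using \eqref{E:dual}, we get
\[ \Big\|\sum_l g_l(T)\otimes V_l\Big\|\ge\frac13\Big\|\sum_{k,l}\ip{\delta_k(g_l)x,y}\,U_k\otimes V_l\Big\|\ge\frac{\ep D}6 . \qedhere \]
\end{proof}

If the $g_k$ are uniformly bounded, then $\|\sum g_kV_k\|_K=O(\sqrt D)$. So we need examples in which $\ep\sqrt D$ is large. They will be built by Fourier analysis in the following two settings.

\begin{enumerate}
\item[(a)] $K=\ol{\bb D}^3$. Put $\Gamma=\bb Z^3$, $\Gamma_+=\bb Z_+^3$ and $L^2=L^2(\bb T^3)$, with characters $e_\gamma(z)=z^\gamma$.
\item[(b)] $K=\cl S$. Let $\Gamma$ be the real symmetric $2\times2$ matrices, and let $\Gamma_+$ be the positive semidefinite ones. The Cayley transform $Z\mapsto(Z-iI)(Z+iI)^{-1}$ identifies the tube $\Gamma+i\operatorname{int}\Gamma_+$ with the interior of $\cl S$. Put $L^2=L^2(\Gamma)$, with characters $e_\gamma(X)=e^{i\tr(\gamma X)}$.
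\end{enumerate}

Let $H^\infty$ be the bounded holomorphic functions on the interior of $K$. In both settings, boundary values identify $H^\infty$ with the bounded functions whose Fourier spectrum lies in $\Gamma_+$, and bounded pointwise convergence implies weak-$*$ convergence of the boundary values. (For tubes, see \cite[Chapter III]{SW}.)

Order $\Gamma$ by the cone $\Gamma_+$, and write $[0,\gamma]$ for the order interval. For measurable $X\subset\Gamma$, let $P_X$ be the projection of $L^2$ onto the functions with spectrum in $X$. For $f\in H^\infty$ we have
\begin{equation}\label{E:causal}
 P_Y\,f\,P_X=0\quad\text{if no point of $Y$ dominates a point of $X$.}
\end{equation}
In setting (b), this is checked first for compact $X$ and $Y$.

A {\it lower set} is a measurable $A\subset\Gamma_+$ which contains $[0,\alpha]$ whenever it contains $\alpha$. For such a set, \eqref{E:causal} gives $P_A(fF)=P_A(fP_AF)$ whenever $F$ has spectrum in $\Gamma_+$. Two subsets of $\Gamma$ are {\it incomparable} if no point of one is comparable with a point of the other.

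A {\it weight} is a function $\mu=\re h\ge0$ with $h\in M_q(H^\infty)$ for some $q$. It defines a semi-inner product
\[ \ip{F,E}_\mu=\int\ip{\mu F,E} \]
on $L^2\otimes\bb C^q$. By \eqref{E:causal}, {\it functions with spectra in incomparable sets are orthogonal for every weight.}

A {\it configuration of size $D$} consists of the following data.
\begin{itemize}
\item Points $\gamma_1,\dots,\gamma_D\in\Gamma_+$ and lower sets $B_k\subset[0,\gamma_k]$, such that $B_k$ and $\gamma_k-B_k$ are disjoint and cover $[0,\gamma_k]$ up to a null set.
\item A finite list of lower sets $A$, whose union $B$ contains every $B_k$, together with masses $m_A>0$ of sum at most $1$.
\end{itemize}
Given a weight $\mu$, put
\[ N(F)=\sum_Am_A\|P_AF\|_\mu^2 \qand N'(E)=\sum_Am_A\|P_{-A}E\|_\mu^2 , \]
and define
\[ \beta_k(F,E)=\ip{P_{B_k}F,\ e_{\gamma_k}P_{-B_k}E}_\mu . \]
We call the configuration {\it $\lambda$-bounded} if, for every weight and all $F,E_1,\dots,E_D$,
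\begin{equation}\label{E:bounded}
 \sum_k|\beta_k(F,E_k)|\le\lambda\,N(F)^{1/2}\Big(\sum_kN'(E_k)\Big)^{1/2}.
\end{equation}

\begin{lemma}\label{L:config}
A $\lambda$-bounded configuration yields $\pi$, $\pi'$ and $\delta_1,\dots,\delta_D$ whose row and column homomorphisms are completely contractive, and which have the following property. Every unit vector $x\in L^2$ with spectrum in $\bigcap_kB_k$ determines vectors $x\in\cl L$ and $y\in\cl L'$ of norm at most $1$ with
\[ \ip{\delta_k(f)x,y}=\frac1\lambda\int f\,x^2\,\ol{e_{\gamma_k}} . \]
\end{lemma}

\begin{proof}
Let $\cl L=P_BL^2$ and $\cl L'=P_{-B}L^2$, with the equivalent Hilbert space norms
\[ \|F\|^2=\sum_A m_A\|P_AF\|_2^2 \qand \|E\|^2=\sum_A m_A\|P_{-A}E\|_2^2 . \]
For $f\in H^\infty$ define $\pi(f)F=P_B(fF)$ and $\pi'(f)^*E=P_{-B}(\ol fE)$. Since $B$ is a lower set, $\pi$ and $\pi'$ are unital homomorphisms. Define $\delta_k$ by
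\[ \ip{\delta_k(f)F,E}_{\cl L'}=\lambda^{-1}\ip{fP_{B_k}F,\ e_{\gamma_k}P_{-B_k}E}_{L^2}. \]
The last assertion of the lemma holds with $y=\ol x$.

To see that $\delta_k$ is a derivation, write
\[ \lambda\ip{\delta_k(fg)F,E}=\ip{gP_{B_k}F,\ \ol f e_{\gamma_k}P_{-B_k}E}_{L^2}. \]
The first function has spectrum in $\Gamma_+$, and the second has spectrum in $\gamma_k-\Gamma_+$. So we may insert the projection $P_{[0,\gamma_k]}=P_{B_k}+P_{\gamma_k-B_k}$. The two resulting terms are $\lambda\ip{\delta_k(f)\pi(g)F,E}$ and $\lambda\ip{\delta_k(g)F,\pi'(f)^*E}$, as required.

Now let $h\in M_q(H^\infty)$ with $\mu=\re h\ge0$. Since each $A$ is a lower set,
\[ \re\ip{\pi(h)F,F}=N(F) \qand \re\ip{\pi'(h)E,E}=N'(E). \]
No point of $B_k$ dominates a point of $\gamma_k-B_k$. Hence $h^*$ contributes nothing to $\beta_k$, and
\[ \ip{\delta_k(h)F,E}=2\lambda^{-1}\beta_k(F,E). \]
Let $\Phi$ be the column homomorphism, and let $\zeta=(E_1,\dots,E_D,F)$. By \eqref{E:bounded},
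\[ \re\ip{\Phi(h)\zeta,\zeta}\ge\sum_kN'(E_k)+N(F)-\frac2\lambda\sum_k|\beta_k(F,E_k)|\ge0 . \]
If $f\in M_q(H^\infty)$ and $\|f\|<1$, apply this to $h=(I+f)(I-f)^{-1}$. It follows that $\Phi(f)=(\Phi(h)-I)(\Phi(h)+I)^{-1}$ is a contraction. So $\Phi$ is completely contractive.

Finally, $\ol\mu=\re h^{t}$ is also a weight. Replacing $(\mu,F,E)$ by $(\ol\mu,\ol E,\ol F)$ leaves $\beta_k$ unchanged and interchanges $N$ with $N'$. Thus \eqref{E:bounded} also holds with a single $E$ and $D$ functions $F_k$. The argument above then applies to the row homomorphism.
\end{proof}

In verifying \eqref{E:bounded}, the sets $B_k$ may be enlarged as follows. Suppose that $X,Y\subset\Gamma_+$ both meet $[0,\gamma_k]$ exactly in $B_k$, and that $\alpha+\alpha'\ge\gamma_k$ never holds for $\alpha\in X$ and $\alpha'\in Y$. Then
\begin{equation}\label{E:enlarge}
 \beta_k(F,E)=\ip{P_XF,\ e_{\gamma_k}P_{-Y}E}_\mu .
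\end{equation}
Indeed, $\alpha$ and $\gamma_k-\alpha'$ are comparable only if $\alpha+\alpha'\le\gamma_k$, and then both $\alpha$ and $\alpha'$ lie in $B_k$.

The next lemma is the heart of the matter for the tridisc.

\begin{lemma}\label{L:tridisc}
In setting {\rm(a)}, for every $n\ge1$ there is a $\lambda$-bounded configuration of size $D=2^n$ with
\[ \lambda\le C_0\,n^2\,2^{n/3}, \]
where $C_0$ is an absolute constant. The points $\gamma_k$ are distinct and have positive entries, and $0\in B_k$ for all $k$.
\end{lemma}

\begin{proof}
{\it The frequencies.} For each binary word $v$ of length $|v|\le n$ and each $i\in\{1,2,3\}$, we define an interval of integers $I_i(v)=[a_i(v),b_i(v))$. Start with $I_i(\emptyset)=[1,2^{2^n})$. Cut $I_i(v)$ at the geometric mean of its endpoints. The left part is $I_i(v0)$ and the right part is $I_i(v1)$, except that the two labels are exchanged when $|v|+1\equiv i\pmod3$.

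The index $k$ will run over the words of length $n$. For these, $b_i(k)=2a_i(k)$. Put
\[ \gamma_k=\big(2a_i(k)-1\big)_{i=1,2,3}, \]
\[ \Delta(v)=\{\alpha\in\bb Z_+^3:\ \alpha_i\ge a_i(v)\text{ for at most one }i\}, \]
and $B_k=\Delta(k)\cap[0,\gamma_k]$. In the $i$th coordinate, the reflection $\alpha\mapsto\gamma_k-\alpha$ interchanges $[0,a_i(k))$ and $I_i(k)$. So $B_k$ and $\gamma_k-B_k$ partition $[0,\gamma_k]$, and $B_k$ is a lower set containing $0$.

For $c\in\{1,2,3\}$, the {\it $c$-colour} of a word is the string of its letters in the positions congruent to $c$ modulo $3$. Let
\[ R_c(v)=\{\alpha\in\bb Z^3:\ \alpha_i\in I_i(v)\text{ for both }i\ne c\}. \]
The construction has the following property.
\begin{quote}
$(*)$ If $v\ne v'$ have the same length and the same $c$-colour, then $R_c(v)$ and $R_c(v')$ are incomparable.
\end{quote}
To see this, note that the first position where $v$ and $v'$ differ is congruent to exactly one of the two indices $i\ne c$. So the disjoint intervals $I_i(v)$ and $I_i(v')$ come in one order for that index, and in the opposite order for the other.

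\smallskip
{\it The cells.} Let $v^-$ denote $v$ without its last letter. For the empty word use the conventions $a_i(\emptyset^-)=0$, $b_i(\emptyset^-)=b_i(\emptyset)$ and $\Delta(\emptyset^-)=\emptyset$. Label the three intervals
\[ [0,a_i(v^-)),\qquad[a_i(v^-),a_i(v)),\qquad[a_i(v),b_i(v^-)) \]
by $0$, $1$ and $2$; some of them may be empty. For $\tau\in\{0,1,2\}^3$, let $X_\tau(v)$ be the product over $i$ of the intervals with labels $\tau_i$. We use only those $\tau$ whose median is $1$. For these $\tau$, the cells $X_\tau(v)$ partition the set
\[ \big(\Delta(v)\setminus\Delta(v^-)\big)\cap\prod_i[0,b_i(v^-)) . \]

Write $k|j$ for the initial segment of $k$ of length $j$. As $j$ increases, $a_i(k|j)$ does not decrease and $b_i(k|j)$ does not increase. Hence the union
\[ Y_k=\bigcup_{j=0}^n\bigcup_\tau X_\tau(k|j) \]
is disjoint, and $B_k\subset Y_k\subset\Delta(k)$. For any $\alpha,\alpha'\in\Delta(k)$, there is an index $i$ with $\alpha_i,\alpha'_i<a_i(k)$, and then $\alpha_i+\alpha_i'<2a_i(k)-1$. Therefore \eqref{E:enlarge} holds with $X=Y=Y_k$.

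For each $\tau$, choose an index $c(\tau)$ such that the other two entries of $\tau$ are at least $1$. Choose also an index $c'(\tau)$ such that the other two entries are at most $1$. Then
\begin{align}
 X_\tau(v)&\subset R_{c(\tau)}(v^-)&&\text{for }|v|\ge1,\label{E:in1}\\
 \gamma_k-X_\tau(k|j)&\subset R_{c'(\tau)}(k)&&\text{for }0\le j\le n.\label{E:in2}
\end{align}

\smallskip
{\it The lower sets.} Fix $j$ and $\tau$. Sort the words $v$ of length $j$ into classes, according to their last letter and the $c(\tau)$-colour of $v^-$. (When $j=0$ there is a single class.) There are at most $4\cdot2^{j/3}$ classes. By $(*)$ and \eqref{E:in1}, the cells $X_\tau(v)$ belonging to one class are pairwise incomparable.

Let $X$ be the union of the cells in a class. Each cell is a product of intervals, so $X$ contains every point lying between two of its points. Hence, if $A$ is the lower set generated by $X$, then $A'=A\setminus X$ is also a lower set. By orthogonality,
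\[ \sum_{v\text{ in the class}}\|P_{X_\tau(v)}F\|_\mu^2=\|P_XF\|_\mu^2\le2\|P_AF\|_\mu^2+2\|P_{A'}F\|_\mu^2 . \]

Put all these sets $A$ and $A'$ on the list, with repetitions, for all $j$, $\tau$ and all classes. Their union contains every $B_k$. At most $216\cdot2^{j/3}$ of them arise from a given $j$. Give each of those the mass $2^{-j/3}/(216(n+1))$, so that the total mass is at most $1$. With $\kappa=432(n+1)$ we obtain
\begin{equation}\label{E:cells}
\begin{aligned}
 \sum_{|v|=j}\|P_{X_\tau(v)}F\|_\mu^2&\le\kappa\,2^{j/3}N(F),\\
 \sum_{|v|=j}\|P_{-X_\tau(v)}E\|_\mu^2&\le\kappa\,2^{j/3}N'(E).
\end{aligned}
\end{equation}
The second inequality is proved in the same way as the first.

\smallskip
{\it The estimate.} Fix $j,\tau$ and $j',\tau'$, and put
\[ F_v=P_{X_\tau(v)}F\quad(|v|=j) \qand E'_k=e_{\gamma_k}P_{-X_{\tau'}(k|j')}E_k . \]
By $(*)$ and \eqref{E:in2}, the functions $E'_k$ whose indices have the same $c'(\tau')$-colour are orthogonal. The words $k$ which extend a given $v$ have at most $2\cdot2^{(n-j)/3}$ such colours. Bessel's inequality within each colour, followed by the Cauchy--Schwarz inequality, gives
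\[ \sum_{k:\ k|j=v}|\ip{F_v,E'_k}_\mu|\le\big(2\cdot2^{(n-j)/3}\big)^{1/2}\,\|F_v\|_\mu\Big(\sum_{k:\ k|j=v}\|E'_k\|_\mu^2\Big)^{1/2}. \]
Now sum over $v$. Apply the first inequality of \eqref{E:cells} to $F$, and the second to each $E_k$. The result is
\[ \sum_k|\ip{F_{k|j},E'_k}_\mu|\le\sqrt2\,\kappa\,2^{n/6}\,2^{j'/6}\,N(F)^{1/2}\Big(\sum_kN'(E_k)\Big)^{1/2}. \]
By \eqref{E:enlarge}, $\beta_k(F,E_k)$ is the sum of $\ip{F_{k|j},E'_k}_\mu$ over all $j,\tau,j',\tau'$. There are $n+1$ values of $j$ and at most $27^2$ pairs $(\tau,\tau')$, and the sum over $j'$ is geometric. This proves \eqref{E:bounded} with $\lambda\le C_0n^22^{n/3}$.
\end{proof}

For the round cone of setting (b), two lower sets are enough.

\begin{lemma}\label{L:cone}
In setting {\rm(b)}, for every $D$ there is a $5$-bounded configuration with
\[ \gamma_k=\begin{bmatrix}2&2t_k\\2t_k&2t_k^2+1\end{bmatrix},\qquad t_k=2Dk,\qquad 1\le k\le D, \]
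and $B_k=\{\alpha\in[0,\gamma_k]:\alpha_{11}<1\}$.
\end{lemma}

\begin{proof}
The sets $B_k$ and $\gamma_k-B_k$ are disjoint, and they cover $[0,\gamma_k]$ apart from the plane $\alpha_{11}=1$. Take the lower sets
\[ A_1=\bigcup_kB_k \qand A_0=\{\alpha\in A_1:\alpha_{11}\le D^{-2}\}, \]
each with mass $\frac12$.

Let $v_l=(-t_l,1)$, so that $\ip{\gamma_kv_l,v_l}=1+2(t_k-t_l)^2$. If $\alpha\in[0,\gamma_k]$, then $\|\alpha^{1/2}v_k\|\le1$. Moreover,
\[ \|\alpha^{1/2}(v_k-v_l)\|=|t_k-t_l|\,\alpha_{11}^{1/2}. \]
There are two consequences.
\begin{enumerate}
\item[(i)] If $\alpha\in[0,\gamma_k]\cap[0,\gamma_l]$ with $k\ne l$, then $\alpha_{11}\le D^{-2}$.
\item[(ii)] If $\alpha\in A_0$, then $\|\alpha^{1/2}v_l\|\le1+2(D-1)\le2D$ for every $l$.
\end{enumerate}

Put $Y_k=A_0\cup B_k$. By (i), the sets $B_k\setminus A_0$ are pairwise incomparable. Hence
\begin{align*}
 \|P_{-Y_k}E\|_\mu&\le\|P_{-A_0}E\|_\mu+\|P_{-(A_1\setminus A_0)}E\|_\mu\\
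 &\le2\|P_{-A_0}E\|_\mu+\|P_{-A_1}E\|_\mu\le\big(10N'(E)\big)^{1/2}.
\end{align*}

We claim that if $k\ne l$ and $\alpha\in Y_k$, then $\gamma_k-\alpha\not\le\gamma_l$. For $\alpha\in B_k$ this follows from (i), because $(\gamma_k-\alpha)_{11}>1$. For $\alpha\in A_0$ it follows from (ii), because
\[ \ip{(\gamma_k-\alpha-\gamma_l)v_l,v_l}\ge8D^2-4D^2>0 . \]
The claim shows that the sets $\gamma_k-Y_k$ are pairwise incomparable. So the functions $e_{\gamma_k}P_{-Y_k}E_k$ are orthogonal.

All points of $A_1$ have $\alpha_{11}<1$, so \eqref{E:enlarge} holds with $X=A_1$ and $Y=Y_k$. Since $\|P_{A_1}F\|_\mu^2\le2N(F)$, Bessel's inequality gives \eqref{E:bounded} with $\lambda=\sqrt{20}<5$.
\end{proof}

\begin{thm}\label{T:main}
The sets $\ol{\bb D}^3$ and $\cl S$ have an unbounded gap. In particular, there are three commuting contractions which satisfy von Neumann's inequality and are not jointly similar to any triple with a commuting unitary dilation.
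\end{thm}

\begin{proof}
Fix $q$. For the tridisc, apply Lemma~\ref{L:config} to the configuration of Lemma~\ref{L:tridisc}, with $x=1$. Then $\ip{\delta_k(f)x,y}=\lambda^{-1}\widehat f(\gamma_k)$. So \eqref{E:dual} holds for $g_k=z^{\gamma_k}$ and $\ep=\lambda^{-1}$. Lemma~\ref{L:twist} provides a commuting triple $T$ of matrices for which $\ol{\bb D}^3$ is a spectral set at level $q$. The matrix polynomial $G=\sum g_kV_k$ has supremum norm at most $3\sqrt D$, and therefore
\begin{equation}\label{E:rate}
 \frac{\|G(T)\|}{\|G\|_{\ol{\bb D}^3}}\ge\frac{\sqrt D}{18\lambda}\ge\frac{2^{n/6}}{18\,C_0\,n^2}.
\end{equation}
The right side tends to infinity with $n$.

For $\cl S$, use the configuration of Lemma~\ref{L:cone}. The $\gamma_k$ are positive definite, so there is $\gamma_0=\eta I$ with $0<\eta<1$ and $\gamma_0\le\gamma_k$ for all $k$. Then $[0,\gamma_0]\subset\bigcap B_k$. Let $x$ be the unit vector whose Fourier transform is a positive multiple of the indicator of $[0,\gamma_0]$. This interval is invariant under $\alpha\mapsto\gamma_0-\alpha$, so $x=e_{\gamma_0}\ol x$. Thus $\int x^2\,\ol{e_{\gamma_0}}=1$, while $\int x^2\,\ol{e_\gamma}=0$ unless $\|\gamma-\gamma_0\|\le\eta$.

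Let $\tilde\gamma_l$ be $\gamma_l$ with the sign of its off-diagonal entries reversed, and put
\[ f_l=e_{\gamma_l-\gamma_0}+e_{\tilde\gamma_l-\gamma_0}\in H^\infty . \]
Distinct matrices among the $\gamma_l$ and $\tilde\gamma_l$ are more than $1$ apart. Hence
\[ \int f_l\,x^2\,\ol{e_{\gamma_k}}=1_{k=l}. \]
Regard $f_l$ as a function on the interior of $\cl S$. The Fej\'er means of its homogeneous expansion are polynomials bounded by $2$, and they converge to $f_l$ pointwise, hence weak-$*$. Since $x^2\in L^1$, Fej\'er means $g_l$ of sufficiently high order satisfy \eqref{E:dual} with $\ep=\frac15$. Lemma~\ref{L:twist} now gives $T$ and $G=\sum g_kV_k$ with
\[ \|G(T)\|\ge\frac{\sqrt D}{180}\,\|G\|_{\cl S}. \]
So $\cl S$ has an unbounded gap as well.

For the last statement, take the direct sum over $n$ of the triples in \eqref{E:rate}. It satisfies von Neumann's inequality. A similarity to a triple with a commuting unitary dilation would bound the left side of \eqref{E:rate} by its condition number, which is impossible.
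\end{proof}

\begin{remark}
The polynomial in \eqref{E:rate} has degree less than $3\cdot2^{2^n}$. Thus, among triples which satisfy von Neumann's inequality exactly, the best constant for matrix polynomials of degree $N$ is at least a fixed multiple of $(\log N)^{1/6}/(\log\log N)^2$. The degrees of its terms are spread over many scales. Compare Hartz \cite{Hartz}, who proved that a fixed constant suffices for homogeneous polynomials in any three commuting contractions.
\end{remark}

\section{Consequences}

An unbounded gap passes from a linear retract to the whole set. This gives the second theorem of the introduction.

\begin{thm}\label{T:symmetric}
Let $\Omega$ be a bounded symmetric domain in its convex circular realization. If $\Omega$ is neither a Euclidean ball nor a product of two Euclidean balls, then $\ol\Omega$ has an unbounded gap.
\end{thm}

\begin{proof}
Suppose that $K'$ has an unbounded gap, and that there are linear maps $\iota$ and $\rho$ with $\iota(K')\subset K$, $\rho(K)\subset K'$ and $\rho\iota=\operatorname{id}$. If $K'$ is a spectral set at level $q$ for $T$, then $K$ is one for $\iota(T)$. Moreover,
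\[ (G\circ\rho)(\iota(T))=G(T) \qand \|G\circ\rho\|_K\le\|G\|_{K'} . \]
So $K$ has an unbounded gap. It therefore suffices to find such maps for $K=\ol\Omega$, with $K'$ equal to $\ol{\bb D}^3$ or $\cl S$.

We use the standard structure theory \cite{Loos}. The domain $\Omega$ is the open unit ball of a norm. If its rank is at least three, the span of three orthogonal minimal tripotents is isometric to $\ell^\infty_3$. By the Hahn--Banach theorem, this subspace is the range of a contractive projection. So we may take $K'=\ol{\bb D}^3$.

The domains of rank one are the Euclidean balls, and the reducible domains of rank two are the products of two balls. There remains the irreducible case of rank two. Here the Peirce $2$-projection of a maximal tripotent is contractive, and the unit ball of its range is a Lie ball of dimension at least three. A Lie ball is convex and invariant under changes of sign of the coordinates. So the projection onto its first three coordinates is contractive. The closed Lie ball of dimension three is linearly isomorphic to $\cl S$, and we may take $K'=\cl S$.
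\end{proof}

For polydiscs this settles the question in every dimension.

\begin{cor}
Every contractive unital homomorphism from $A(\bb D^d)$ into the operators on a Hilbert space is completely bounded if and only if $d\le2$. For $d\ge3$ and every $q$, there is a $q$-contractive unital homomorphism which is not completely bounded.
\end{cor}

\begin{proof}
For $d\le2$, the dilation theorems of Sz.-Nagy and Ando show that such homomorphisms are completely contractive. For $d\ge3$, apply Theorem~\ref{T:symmetric} and take a direct sum.
\end{proof}

We turn to two polynomially convex quotients. The closed {\it tetrablock} is the image of $\cl S$ under $Z\mapsto(z_{11},z_{22},\det Z)$; see \cite{AWY}. The closed {\it symmetrized polydisc} is the image of $\ol{\bb D}^d$ under the elementary symmetric functions. Rational dilation holds on the symmetrized bidisc \cite{AY}. For the tetrablock, a counterexample was proposed in \cite{Pal}, but Ball and Sau \cite{BS} showed that the argument does not decide the question. The next result shows that rational dilation fails there even up to similarity.

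\begin{cor}
The closed tetrablock has an unbounded gap. So does the closed symmetrized polydisc in every dimension $d\ge3$.
\end{cor}

\begin{proof}
Conjugation by $\operatorname{diag}(1,-1)$ commutes with the Cayley transform and leaves each $f_l$ in the proof of Theorem~\ref{T:main} invariant. So the polynomials $g_l$ are even in $z_{12}$. Therefore $G$ is a matrix polynomial in $z_{11}$, $z_{22}$ and $\det Z$. The tuple $(T_{11},T_{22},T_{11}T_{22}-T_{12}^2)$ gives the first assertion.

For the second, retain at least $D/6$ of the points $\gamma_k$ from Lemma~\ref{L:tridisc}, no two of which are permutations of each other. The configuration remains $\lambda$-bounded. Let $p_k$ be the monomial symmetric polynomial in $d$ variables with exponents $\gamma_k$. Then $|p_k|\le d^3$ on $\ol{\bb D}^d$, and $g_k=p_k(z_1,z_2,z_3,0,\dots,0)$ satisfies $\widehat{g_l}(\gamma_k)=1_{k=l}$. Apply Lemma~\ref{L:twist} to these $g_k$, and take the elementary symmetric functions of $(T_1,T_2,T_3,0,\dots,0)$. The symmetric matrix polynomial $\sum p_kV_k$ gives the lower bound \eqref{E:rate}, up to a factor depending only on $d$.
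\end{proof}

Finally we return to the numerical range. By \cite{OpenAI} and \cite{DPW}, the closed numerical range of a single operator is always a complete $2$-spectral set and a complete $\frac54$-numerical radius set. For commuting triples, no scalar hypothesis restores a bound of this kind.

\begin{cor}
Let $K_1,K_2,K_3\subset\bb C$ be compact convex sets with nonempty interior, let $K=K_1\times K_2\times K_3$, and let $q\ge1$. There is a commuting triple $A$ with $\ol{W(A_i)}=K_i$ such that
\[ w(G(A))\le\|G(A)\|\le\|G\|_K \]
for all $q\times q$ matrix polynomials $G$, while $K$ is not a complete $C$-numerical radius set for $A$ for any $C$.
\end{cor}

\begin{proof}
Let $\Phi$ be a $q$-contractive unital homomorphism of $A(\bb D^3)$ which is not completely bounded. Choose Riemann maps $\phi_i$ onto the interiors of the $K_i$. They extend to homeomorphisms of $\ol{\bb D}$ onto $K_i$. By Mergelyan's theorem, composition with $\phi_1\times\phi_2\times\phi_3$ carries the polynomials on $K$ completely isometrically onto a dense subalgebra of $A(\bb D^3)$.

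Let $M$ be a commuting normal triple with joint spectrum $K$, and put $A_i=\Phi(\phi_i(z_i))\oplus M_i$. Then $K$ is a spectral set at level $q$ for $A$, and is not a complete $C$-spectral set for any $C$. Since $\|X\|\le2w(X)$ for every operator $X$, it is not a complete $C$-numerical radius set either.

For a unit vector $\xi$, the functional $p\mapsto\ip{p(A)\xi,\xi}$ is unital and contractive. So it is given by a probability measure on $K$, and convexity yields $W(A_i)\subset K_i$. The normal summand gives $\ol{W(A_i)}=K_i$.
\end{proof}

\begin{remark}
Our argument does not apply to Euclidean balls or to products of two balls. The disc and the bidisc belong to these families and have no gap at all. We make no claim about the other members.
\end{remark}

\end{document}
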